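\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amsfonts, amssymb}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[dfn]{Remark}
\newtheorem{exa}[dfn]{Example}

\newtheoremstyle{athm}{}{}{\itshape}{}{\bfseries}{}{.5em}{\thmnote{#3}}
\theoremstyle{athm}
\newtheorem*{athm}{}

\newcommand{\z}{\mathbb{Z}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ppp}{\mathfrak{p}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\arr}{\rightarrow}
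\newcommand{\se}{\subseteq}
\newcommand{\sh}{\mathbin{\sqcup\mkern-3mu\sqcup}}
\newcommand{\chr}{\operatorname{char}}

\begin{document}

\title[Optimal homology stability for $\GL_n$]
{Optimal homology stability for $\GL_n$ over algebraically closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an algebraically closed field and $l$ a positive integer. We prove
that $H_m(\GL_{n-1}(F),\z/l) \arr H_m(\GL_n(F),\z/l)$ is bijective for
$m \le 2n-2$ and surjective for $m=2n-1$. This raises the known slope of
stability from $5/3$ to $2$. Surjectivity fails for $m=2n$ when $l$ is a prime
different from the characteristic. As a consequence the Friedlander--Milnor
conjecture holds for $\GL_n$ and $\SL_n$ in all degrees up to $2n$, and in
particular for the fourth homology of $\SL_2(\C)$.
\end{abstract}

\maketitle

\section*{Introduction}

Let $F$ be an algebraically closed field. Dupont and Sah proved that the
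pre-Bloch group $\ppp(F)$ is divisible \cite{dupont-sah}. In terms of general
linear groups this amounts to
\[
H_3(\GL_2(F),\GL_1(F);\z/l)=0
\]
for every positive integer $l$. Suslin's stability theorem, valid over every
infinite field, gives the vanishing of $H_m(\GL_n(F),\GL_{n-1}(F);\z/l)$ only
for $m<n$ \cite{suslin1985}. The Friedlander--Milnor conjecture
\cite{friedlander-mislin}, \cite{milnor} predicts much more. Since
$U(n)/U(n-1)$ is a sphere of dimension $2n-1$, the groups for $F=\C$ should
vanish for all $m<2n$.

Mirzaii showed that the vanishing for $m=n+1$ is equivalent to a divisibility
property of the higher pre-Bloch group $\ppp_n(F)$ \cite[Thm. 3.4]{mirzaii}. He
conjectured this property and proved it for $n \le 4$. Galatius, Kupers and
Randal-Williams settled his conjecture by proving the vanishing for $m<5n/3$
\cite{gkrw}. To our knowledge this is the best range known for a general $F$.
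Over the algebraic closure of a finite field the range $m<2n$ follows from
Quillen's computations \cite{quillen}. We obtain it for every $F$.

\begin{athm}[Theorem \ref{main}.]
Let $F$ be algebraically closed and let $l$ and $n$ be positive integers. Then
\[
H_m(\GL_n(F),\GL_{n-1}(F);\z/l)=0 \quad \text{for } m<2n.
\]
If $l$ is a prime different from $\chr(F)$, this group is nonzero for $m=2n$.
\end{athm}

The Friedlander--Milnor conjecture is known for the stable group by the work of
Suslin \cite{suslin1983}, \cite{suslin1984}. So the theorem yields unstable
cases of it. Over the complex numbers they read as follows.

\begin{athm}[Corollary \ref{FMC}.]
Let $G=\GL_n(\C)$ or $\SL_n(\C)$ and let $A$ be a finite abelian group. Then
$H_m(BG,A) \arr H_m(BG^{\rm top},A)$ is bijective for $m \le 2n$.
\end{athm}

In $BG$ the group is discrete, and in $BG^{\rm top}$ it is a Lie group. The
range that follows from \cite{gkrw} is $m<(5n+2)/3$. The first cases beyond it
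are $H_4(\SL_2(\C))$ and $H_6(\SL_3(\C))$. We do not prove the conjecture in
degrees above $2n$. Proofs in all degrees have been announced, for groups of
small rank in \cite{morel} and in general in the preprint \cite{amrani}. We know
of no complete published proof, and we do not use these works.

The proof starts from the observation of \cite{gkrw} that stability is governed
by the homology of $\GL_n$ with coefficients in the tensor square
$\St \otimes \St$ of the Steinberg module. The zeroth homology is computed
there. Kupers, Rudenko and Sierra described the first homology rationally in
terms of multiple polylogarithms and a generalization of the five-term relation,
which they call the decomposition relation \cite{krs}. We show that the first
homology vanishes modulo every prime (Theorem \ref{h1}). The main new step is
Proposition \ref{euclid}, in which the decomposition relation is used to lower
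the degree of a polynomial family of polylogarithms. For $n=2$ an induction on
the degree is already the basis of the proof of Dupont and Sah.

The paper is arranged as follows.

Section \ref{steinberg} describes $\St \otimes \St$ as a module of words and
determines its restriction to the stabilizer of a linear form.

Section \ref{symbols} introduces a group of symbols $\sss_n(F)$, which takes the
place of the higher pre-Bloch group, and proves the vanishing of the first
homology.

Theorem \ref{main} is proved in Section \ref{finite-coeff}, and Corollary
\ref{FMC} in Section \ref{lower}.

Section \ref{generalization} weakens the hypothesis on $F$. For $l=2$ we find
exactly which infinite fields have the range $m<2n$.

\subsection*{Notation}
All fields $F$, $k$, $K$, $E$ are infinite, and $\GL_n$ means $\GL_n(F)$. Unless
we say otherwise, $l$ is a prime, possibly equal to $\chr(F)$, and
$\Lambda=\z/l$. For a set $X$, $\Lambda[X]$ is the $\Lambda$-vector space with
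basis $X$. The set of lines in a vector space $V$ is $\pp(V)$, and $[v]$ is the
line spanned by $v$. A row $x=(x_1,\dots,x_n)$ is regarded as the linear form
$e_i \mapsto x_i$, and $\one=(1,\dots,1)$.

\section{The double Steinberg module}\label{steinberg}

The description of $\St\otimes\St$ by words comes from the Koszul duality of
\cite{mnp} and \cite{mpw}. With rational coefficients, the elements
$c(v_1,\dots,v_r)$ below and decompositions like that of Proposition
\ref{decomp} are studied in \cite{crr} and \cite{krs}. We need these facts
modulo $l$, so we give proofs.

Let $A$ be a $\Lambda$-vector space and let $\beta$ be a linear map on
$A \otimes A$ with $\beta(a\otimes b)=-\beta(b \otimes a)$. We call
$z \in A^{\otimes n}$ {\it closed} if for every $1 \le i<n$ it is killed by
$\beta$ applied in the places $i,i+1$. The shuffle product $z \sh z'$ of closed
tensors is closed. Indeed, the terms in which both places come from the same
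factor are killed, and the others cancel in pairs. A sum of shuffle products of
tensors of positive length is called {\it decomposable}.

If $A=A_0 \oplus A_1$, we write $\rho$ for the projection of $A^{\otimes n}$
onto
\[
\bigoplus_{m=0}^n A_0^{\otimes m}\otimes A_1^{\otimes (n-m)}.
\]

\begin{lem}\label{unique}
Suppose that $\beta$ is zero on $A_0 \otimes A_0$ and injective on
$A_1\otimes A_0$. Then $\rho$ is injective on closed tensors.
\end{lem}
\begin{proof}
Let $z \neq 0$ be closed with $\rho(z)=0$. Write $z=\sum z_\epsilon$ with
$\epsilon \in \{0,1\}^n$ and
$z_\epsilon \in A_{\epsilon_1}\otimes \dots \otimes A_{\epsilon_n}$. Among the
$\epsilon$ with $z_\epsilon \ne 0$, take the one for which $\sum \epsilon_i2^i$
is largest. Since $\rho(z)=0$, we have $(\epsilon_i,\epsilon_{i+1})=(1,0)$ for
some $i$. The components obtained by changing this pair to $(0,1)$ or $(1,1)$
are zero, and the one obtained by changing it to $(0,0)$ is killed by $\beta$ in
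the places $i,i+1$. Hence $z_\epsilon$ is killed too. This contradicts the
injectivity.
\end{proof}

Let $V$ be an $F$-vector space of dimension $n$ and take $A=\Lambda[\pp(V)]$.
Define $\beta$, with values in the vector space whose basis is the set of pairs
(plane, line in that plane), by $\beta(a \otimes a)=0$ and
\[
\beta(a \otimes b)=(a+b,a)-(a+b,b) \quad \text{for lines } a \neq b.
\]
A {\it frame} is a sequence $L=(L_1,\dots,L_n)$ of lines with direct sum $V$. We
identify it with $L_1 \otimes \dots \otimes L_n$.

\begin{dfn}
$M(V)$ is the $\GL(V)$-module of closed linear combinations $z=\sum z(L)L$ of
frames. By convention $M(0)=\Lambda$.
\end{dfn}

Let $\mathcal{F}$ be the set of complete flags of $V$. A {\it panel} is the set
of all flags obtained from a given one by varying its member of one dimension
$i$, where $0<i<n$. The Steinberg module $\St(V) \se \Lambda[\mathcal{F}]$
consists of the chains whose coefficients add up to zero on each panel.

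\begin{lem}\label{words}
There is an isomorphism $\St(V)\otimes \St(V) \simeq M(V)$ of $\GL(V)$-modules,
compatible with field extensions.
\end{lem}
\begin{proof}
For a frame $L$, let $L^+$ be the flag with members $L_1+\dots+L_i$ and $L^-$
the flag with members $L_i+\dots+L_n$. Then $L \mapsto (L^+,L^-)$ is a bijection
onto the pairs of opposite flags. Regard $f \in \St(V)\otimes\St(V)$ as a
function on $\mathcal{F}\times\mathcal{F}$ and put $z(L)=f(L^+,L^-)$.

If two flags are not opposite, then the first lies in a panel all of whose other
members are farther from the second in the building. By descending induction on
the distance, $z$ determines $f$.

Fix $i$, the lines $L_j$ for $j \ne i,i+1$, and the plane $\Pi=L_i+L_{i+1}$. For
distinct lines $a,b \se \Pi$ let $L_{ab}$ be the frame with $a,b$ in the places
$i,i+1$. The flag $U_a=L_{ab}^+$ depends only on $a$, the flag $U'_b=L_{ab}^-$
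depends only on $b$, and each runs through a panel. Thus
\[
\sum_{b \neq a} z(L_{ab})=-f(U_a,U'_a)=\sum_{b \ne a} z(L_{ba}).
\]
These equalities say that $z$ is closed.

Conversely let $z \in M(V)$. Consider the apartment class
\[
{\rm ap}(L)=\sum_{\tau} {\rm sgn}(\tau)(L_{\tau(1)},\dots,L_{\tau(n)})^+
\in \St(V)
\]
and put $f=\sum z(L)\,{\rm ap}(L)\otimes L^-$. The only flag in ${\rm ap}(L)$
opposite to $L^-$ is $L^+$, so $f(L^+,L^-)=z(L)$. It remains to check the panel
condition in the second variable. The frames $L$ with $L^-$ in a given panel
form a union of families $\{L_{ab}\}$ as above. The part $\theta(a)$ of
${\rm ap}(L_{ab})$ in which $a$ precedes $b$ does not depend on $b$, and
${\rm ap}(L_{ab})=\theta(a)-\theta(b)$. Since $z$ is closed,
$\sum_{a\neq b} z(L_{ab})\,{\rm ap}(L_{ab})=0$.
\end{proof}

\begin{thm}[{\cite[Thm. C]{gkrw}}]\label{h0}
The bilinear form for which $\mathcal{F}$ is an orthonormal basis induces an
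isomorphism $H_0(\GL(V),\St(V)\otimes\St(V)) \simeq \Lambda$.
\end{thm}

In particular $H_0(\GL_n,M(F^n))$ is unchanged by extensions of $F$.

For linearly independent vectors $v_1,\dots,v_r$ define a tensor
$c(v_1,\dots,v_r)$ by $c(\emptyset)=1$ and
\begin{multline}\label{recursion}
c(v_1,\dots,v_r)=c(v_1,\dots,v_{r-1})\otimes [v_r]\\
+\sum_{i=1}^{r-1}\big(c(\dots,\widehat{v_i},\dots)
-c(\dots,\widehat{v_{i+1}},\dots)\big)\otimes[v_i-v_{i+1}].
\end{multline}
This is Goncharov's differential equation for iterated integrals
\cite{goncharov}. We write $c_n=c(e_1,\dots,e_n)$.

\begin{lem}\label{cox}
Let $v_1,\dots,v_r$ be a basis of $V$, $r\ge1$, and let $c=c(v_1,\dots,v_r)$.
\par {\rm (i)} The tensor $c$ is a combination of frames made of lines $[v_i]$
and $[v_i-v_j]$. Each of them begins with a line $[v_i]$. The part of $c$
involving no line $[v_i-v_j]$ is $[v_1]\otimes\dots\otimes[v_r]$.
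\par {\rm (ii)} Let $\lambda$ be a linear map on $\Lambda[\pp(V)]$ such that
$\lambda[v_i-v_j]=0$ whenever $\lambda[v_i]\ne\lambda[v_j]$. Then
$\lambda^{\otimes r}(c)=\lambda[v_1]\otimes\dots\otimes\lambda[v_r]$.
\par {\rm (iii)} $c \in M(V)$.
\end{lem}
\begin{proof}
We use induction on $r$. Part (i) is immediate from (\ref{recursion}). In (ii)
the $i$-th term of the sum in (\ref{recursion}) goes to zero. Its first factor
does so if $\lambda[v_i]=\lambda[v_{i+1}]$, and its second factor does so
otherwise.

For (iii) only the last two places need to be checked. Put $v_{r+1}=0$ and
read $[v_0-v_j]$ as $0$. Then (\ref{recursion}) becomes
\[
c=\sum_{i=1}^r c(\dots,\widehat{v_i},\dots)\otimes
([v_i-v_{i+1}]-[v_{i-1}-v_i]).
\]
Apply this formula twice, and consider the tensor of length two that follows
$c(\dots,\widehat{v_i},\dots,\widehat{v_j},\dots)$. If $j>i+1$, it has the form
$x\otimes y+y\otimes x$ and is killed by $\beta$. If $j=i+1$, put
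$x_{ab}=[v_{i-1+a}-v_{i-1+b}]$. The tensor is
\[
(x_{23}-x_{02})\otimes(x_{12}-x_{01})+(x_{13}-x_{01})\otimes(x_{23}-x_{12}).
\]
Modulo tensors $x\otimes y+y\otimes x$ it equals
\[
(x_{01}\otimes x_{12}+x_{12}\otimes x_{02}+x_{02}\otimes x_{01})
+(x_{23}\otimes x_{12}+x_{12}\otimes x_{13}+x_{13}\otimes x_{23}).
\]
Each bracket is either zero or a cyclic sum over three lines in a plane. So it
is killed by $\beta$.
\end{proof}

\begin{prp}\label{decomp}
Let $h$ be a nonzero linear form on $V$. Every $z \in M(V)$ is uniquely a sum
\[
z=\sum w_{W,v}\sh c(v_1,\dots,v_r), \qquad w_{W,v} \in M(W),
\]
over the subspaces $W \se \ker(h)$ and the sequences $v=(v_1,\dots,v_r)$ with
$h(v_i)=1$ and $V=W\oplus Fv_1\oplus\dots\oplus Fv_r$. For $W=0$ we have
$w_{0,v}=z([v_1],\dots,[v_n])$.
\end{prp}
\begin{proof}
Let $A_0$ be spanned by the lines in $\ker(h)$ and $A_1$ by the other lines.
Follow $\beta$ by the projection that kills the pairs whose plane lies in
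$\ker(h)$. The composite satisfies the hypotheses of Lemma \ref{unique}, because
any other plane meets $\ker(h)$ in exactly one line. So $\rho$ is injective on
$M(V)$.

Write $\rho(z)=\sum w_{W,v}\otimes[v_1]\otimes\dots\otimes[v_r]$, where
$w_{W,v}$ is a combination of frames of $W$. The equations which say that
$w_{W,v}$ is closed are among those which say that $z$ is closed. Thus
$w_{W,v}\in M(W)$. By Lemma \ref{cox}(i),
\begin{equation}\label{rho}
\rho(w\sh c(v_1,\dots,v_r))=w\otimes[v_1]\otimes\dots\otimes[v_r]
\end{equation}
for every $w \in M(W)$. The proposition follows.
\end{proof}

\begin{cor}\label{mirabolic}
Let $P_n \se \GL_n$ be the stabilizer of the form $\one$, where $n\geq 1$. Then
\[
H_j(P_n,M(F^n))\simeq\bigoplus_{m=0}^{n-1}H_j(\GL_m,M(F^m)),
\]
compatibly with field extensions.
\end{cor}
\begin{proof}
The group $P_n$ acts transitively on the pairs $(W,v)$ with $\dim W=m$, and the
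stabilizer of $(W,v)$ is $\GL(W)$. Apply Shapiro's lemma.
\end{proof}

\section{Higher symbols}\label{symbols}

This section is devoted to the following theorem.

\begin{thm}\label{h1}
Let $F$ be algebraically closed. Then $\hh_n(F):=H_1(\GL_n,M(F^n))$ is zero for
all $n \ge 0$.
\end{thm}

The case $n=0$ is trivial. {\it For the rest of the section we fix $n \ge 1$ and
assume that $\hh_m$ vanishes on all algebraically closed fields for $m<n$.}

\begin{dfn}
Let $\mathcal{X}$ be the set of nonzero linear forms on $F^n$ and let $I$ be the
kernel of the augmentation $\Lambda[\mathcal{X}]\arr\Lambda$. Set
\[
\sss_n(F):=H_0(\GL_n,M(F^n)\otimes I).
\]
The class of $z\otimes((h')-(h))$ is denoted by $\{z;h,h'\}$. For a nonzero row
$x$ we put $\lan x\ran=\lan x_1,\dots,x_n\ran:=\{c_n;\one,x\}$.
\end{dfn}

The symbol $\{z;h,h'\}$ is linear in $z$ and invariant under $\GL_n$, and
\[
\{z;h,h'\}+\{z;h',h''\}=\{z;h,h''\}.
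\]
Since $\mathcal{X}=\GL_n/P_n$, there is an exact sequence
\[
H_1(P_n,M(F^n))\arr\hh_n(F)\overset{\delta}{\longrightarrow}\sss_n(F).
\]
By Corollary \ref{mirabolic} and the induction hypothesis, $\delta$ is injective
when $F$ is algebraically closed. On a cycle in the homogeneous bar complex it
is given, up to sign, by
\begin{equation}\label{delta}
\sum_i z_i\otimes(1,g_i)\longmapsto\sum_i\{z_i;h,g_ih\},
\end{equation}
where $h \in \mathcal{X}$ may be chosen freely.

Now let $k \se K$ be algebraically closed fields, and let $\sss_n(K/k)$ be the
cokernel of $\sss_n(k)\arr\sss_n(K)$.

\begin{lem}\label{products}
Let $K^n=V_1\oplus V_2$ with $V_1,V_2\ne0$, and let $z_i\in M(V_i)$. Then
$\{z_1\sh z_2;h,h'\}=0$ in $\sss_n(K/k)$ for all $h,h'$.
\end{lem}
\begin{proof}
We may assume that the decomposition is the standard one,
$K^{n_1}\oplus K^{n_2}$. For $F=k$ or $K$ put $G=\GL_{n_1}\times\GL_{n_2}$ and
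$M'=M(F^{n_1})\otimes M(F^{n_2})$. By the K\"unneth formula and the induction
hypothesis, $H_1(G,M')=0$. Therefore
\[
H_0(G,M'\otimes I)=
\ker\big(H_0(G,M'\otimes\Lambda[\mathcal{X}])\arr H_0(G,M')\big).
\]
The group $G$ has three orbits on $\mathcal{X}$, with stabilizers
$P_{n_1}\times P_{n_2}$, $P_{n_1}\times\GL_{n_2}$ and $\GL_{n_1}\times P_{n_2}$.
By Theorem \ref{h0} and Corollary \ref{mirabolic}, the two groups on the right
are unchanged by the extension $k \se K$. So the same holds for
$H_0(G,M'\otimes I)$. Our symbol lies in the image of this group under the map
induced by $\sh$.
\end{proof}

If $h$ does not vanish on a line $a=[v]$, we write $(h'/h)(a)$ for $h'(v)/h(v)$.
Part (i) of the next lemma is a version modulo $l$ of the decomposition relation
of \cite[Thm. C.a]{krs}. For $z=c_2$ it is the five-term relation.

\begin{lem}\label{relations}
The following relations hold in $\sss_n(K/k)$.
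\par {\rm (i)} For $z\in M(K^n)$,
\[
\{z;h,h'\}=\sum_L z(L)\,\lan (h'/h)(L_1),\dots,(h'/h)(L_n)\ran,
\]
where $L$ runs over the frames with no line in $\ker(h)$.
\par {\rm (ii)} For $x \neq 0$ and $0<r<n$, the sum of $\lan y\ran$ over the
shuffles $y$ of $(x_1,\dots,x_r)$ and $(x_{r+1},\dots,x_n)$ is zero.
\end{lem}
\begin{proof}
(i) Decompose $z$ by Proposition \ref{decomp}. The terms with $W\ne0$ contribute
nothing by Lemma \ref{products}. For the others, a change of basis gives
$\{c(v_1,\dots,v_n);h,h'\}=\lan h'(v_1),\dots,h'(v_n)\ran$.

(ii) Apply (i) and Lemma \ref{products} to
$z=c(e_1,\dots,e_r)\sh c(e_{r+1},\dots,e_n)$ with $h=\one$ and $h'=x$.
\end{proof}

Let $t\in K$ be transcendental over $k$ and put
$D=(k(t)^\ast/k^\ast)\otimes_{\z}\Lambda$. We write $(f)\in D$ for the class of
$f$, with the convention $(0)=0$. The classes $(t-p)$, $p\in k$, form a basis of
$D$. Define
\[
J_t:D^{\otimes n}\arr\sss_n(K/k),\qquad
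(t-p_1)\otimes\dots\otimes(t-p_n)\mapsto\lan t-p_1,\dots,t-p_n\ran.
\]
By Lemma \ref{relations}(ii), $J_t$ kills decomposable tensors.

A row $X\in k(t)^n$ defines a linear map $\Lambda[\pp(k^n)]\arr D$ by
$[v]\mapsto(X(v))$. We denote this map and its tensor powers by $X_\ast$. They
commute with shuffle products.

\begin{prp}\label{euclid}
For every $z\in M(k^n)$ and every nonzero $X\in k[t]^n$ we have
\[
\{z;\one,X\}=J_t(X_\ast z)\quad\text{in }\sss_n(K/k).
\]
\end{prp}
\begin{proof}
We use induction on $d=\max\deg X_i$. For $d=0$ both sides are zero. Let
$d\ge1$.

{\it Step 1: reduction to monic polynomials.} Let $h\in k^n$ be the row of
coefficients of $t^d$ in $X$. Then $\{z;\one,X\}=\{z;h,X\}$ in $\sss_n(K/k)$.
Decompose $z$ over $k$ with respect to $h$, using Proposition \ref{decomp}. On a
term with $W\ne0$ the left side vanishes by Lemma \ref{products}, and the right
side vanishes because $J_t$ kills decomposable tensors. For a term
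$c(v_1,\dots,v_n)$ the polynomials $X(v_i)$ are monic of degree $d$. After a
change of basis over $k$, it remains to prove
\[
\lan X\ran=J_t(X_\ast c_n)
\]
when all the $X_i$ are monic of degree $d$.

{\it Step 2: lowering the degree.} Choose a root $p_i\in k$ of $X_i$ and put
$Y=(t-p_1,\dots,t-p_n)$. By Lemma \ref{cox}(ii),
$Y_\ast c_n=(t-p_1)\otimes\dots\otimes(t-p_n)$. Hence
$\lan Y\ran=J_t(Y_\ast c_n)$.

Let $\mathcal{L}$ be the set of frames that occur in $c_n$ and have no line in
$\ker(Y)$. For $L\in\mathcal{L}$ consider the nonzero row
$R^L=((X/Y)(L_1),\dots,(X/Y)(L_n))$. By Lemma \ref{cox}(i) each of its entries
has the form
\[
\frac{X_i}{t-p_i}\qquad\text{or}\qquad\frac{X_i-X_j}{p_j-p_i}.
\]
Both are polynomials of degree less than $d$. So by induction
$\lan R^L\ran=J_t(R^L_\ast c_n)$. Lemma \ref{relations}(i) gives
\[
\lan X\ran=\lan Y\ran+\{c_n;Y,X\}
=\lan Y\ran+\sum_{L\in\mathcal{L}}c_n(L)\lan R^L\ran .
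\]
It is therefore enough to prove that, modulo decomposable tensors,
\begin{equation}\label{symbol}
X_\ast c_n\equiv Y_\ast c_n+\sum_{L\in\mathcal{L}}c_n(L)\,R^L_\ast c_n
\quad\text{in }D^{\otimes n}.
\end{equation}

{\it Step 3: closed tensors in two variables.} Let $u$ be a new variable. Let
$\Gamma\se k(t,u)^\ast$ be generated by $k(t)^\ast$ and the elements $u+r$ with
$r\in k(t)$. Then
\[
A:=(\Gamma/k^\ast)\otimes_{\z}\Lambda=A_0\oplus A_1,
\]
where $A_0=D$ and $A_1$ has the classes $(u+r)$ as a basis. The tame symbols at
the points $u=-r$ induce a skew-symmetric map
\[
\partial:A\otimes A\arr\bigoplus_{r\in k(t)}D.
\]
It is zero on $A_0\otimes A_0$. With a suitable sign convention it sends
$(u+r)\otimes a$, for $a\in D$, to $a$ in the $r$-th summand. So Lemma
\ref{unique} applies to $\partial$.

A $k$-linear map $Z:k^m\arr k(t)+k(t)u$ defines
$Z_\ast:\Lambda[\pp(k^m)]\arr A$ as before. We claim that $Z_\ast$ takes
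$M(k^m)$ to tensors closed for $\partial$. Let $\Pi\se k^m$ be a plane, fix a
line $e\se\Pi$, and put $\theta(a)=\partial(Z_\ast a\otimes Z_\ast e)$ for lines
$a \se \Pi$. It suffices to show that
\[
\partial(Z_\ast a\otimes Z_\ast b)=\theta(a)-\theta(b)
\]
for all lines $a,b\se\Pi$, for then $\partial\circ(Z_\ast\otimes Z_\ast)$
factors through $\beta$. The tame symbols of $(f,f)$ are $\pm1$, so
$\partial((f)\otimes(f))=0$. This settles the case in which two of $a,b,e$
coincide. It also settles the case in which $Z$ is not injective on $\Pi$, where
all three terms are zero. In the remaining case choose generators of $a,b,e$
whose images satisfy $f_a+f_b=f_e$. The required equality is then the Steinberg
relation for the pair $(f_a/f_e,f_b/f_e)$. This proves the claim.

For $r\in k(t)^m$ put $C(r)=(u+r_1,\dots,u+r_m)_\ast c_m$. For every
$b\in D^{\otimes(n-m)}$ the tensor $b\sh C(r)$ is closed. As in (\ref{rho}),
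\[
\rho(b\sh C(r))=b\otimes(u+r_1)\otimes\dots\otimes(u+r_m).
\]
By Lemma \ref{unique}, every closed $\omega\in A^{\otimes n}$ therefore
satisfies
\begin{equation}\label{expand}
\omega=\sum_r b_r\sh C(r),\quad\text{where}\quad
\rho(\omega)=\sum_r b_r\otimes(u+r_1)\otimes\dots\otimes(u+r_m).
\end{equation}
Here $r$ runs over the rows of all lengths $0\le m\le n$.

{\it Step 4: proof of {\rm (\ref{symbol})}.} Take $\omega=(X+uY)_\ast c_n$. We
have
\[
(X+uY)_\ast[v]=
\begin{cases}
(Y(v))+(u+X(v)/Y(v)) & \text{if } Y(v)\ne0,\\
(X(v)) & \text{if } Y(v)=0.
\end{cases}
\]
The component of $\omega$ in $A_1^{\otimes n}$ is thus
$\sum_{L\in\mathcal{L}}c_n(L)\,(u+R^L_1)\otimes\dots\otimes(u+R^L_n)$. The
$A_0$-component of $(X+uY)_\ast$ sends $[e_i]$ to $(t-p_i)$, and it sends
$[e_i-e_j]$ to zero if $p_i\ne p_j$. By Lemma \ref{cox}(ii) the component of
$\omega$ in $A_0^{\otimes n}$ is $Y_\ast c_n$. The terms of (\ref{expand}) with
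$0<m<n$ are decomposable, so
\[
\omega\equiv Y_\ast c_n+\sum_{L\in\mathcal{L}}c_n(L)\,C(R^L).
\]
Apply in every place the linear map $A\arr D$ that is the identity on $D$ and
sends $(u+r)$ to $(r)$. It takes $C(R^L)$ to $R^L_\ast c_n$. It takes
$(X+uY)_\ast[v]$ to $(X(v))$ for $v=e_i$, because $X_i\ne0$, and for
$v=e_i-e_j$, because then $Y(v)\in k$. Hence it takes $\omega$ to $X_\ast c_n$,
and we obtain (\ref{symbol}).
\end{proof}

\begin{cor}\label{constant}
For every $z\in M(k^n)$ and every nonzero $X\in k[t]^n$, the symbol
$\{z;\one,X\}\in\sss_n(K)$ comes from $\sss_n(k)$.
\end{cor}
\begin{proof}
By Proposition \ref{euclid} it suffices to show that $J_t=0$. Let
$p_1,\dots,p_n\in k$ and choose $s\in K$ with $s^l=t-p_1$. Then $s$ is
transcendental over $k$, and $t-p_i=s^l+p_1-p_i$. The differences of these
polynomials in $s$ are constant. Proposition \ref{euclid}, with $s$ in place of
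$t$, and Lemma \ref{cox}(ii) give
\[
\lan t-p_1,\dots,t-p_n\ran=
J_s\big((s^l)\otimes(s^l+p_1-p_2)\otimes\dots\otimes(s^l+p_1-p_n)\big).
\]
This is zero, since $(s^l)=l\,(s)=0$.
\end{proof}

\begin{lem}\label{special}
If $F$ is algebraically closed, then $\hh_n(F)\arr\hh_n(E)$ is injective for
every field extension $F \se E$.
\end{lem}
\begin{proof}
Suppose that a cycle over $F$ is the boundary of a chain
$\sum z_j\otimes[g_j|g_j']$ in the bar complex over $E$. Choose generators in
$F^n$ for the lines in the cycle, choose generators $v$ for the lines in the
$z_j$, and add the vectors $g_j^{-1}v$. Let $B\se E$ be the $F$-algebra
generated by the coordinates of these finitely many vectors, the inverses of all
nonzero minors formed from them, and the entries of the matrices $g_j$, $g_j'$
and their inverses. By the Nullstellensatz there is an $F$-homomorphism
$B\arr F$. It preserves the rank of every subset of our vectors. So it takes
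each $z_j$ to an element of $M(F^n)$, and it takes the chain to a chain over $F$
with the same boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{h1}]
Let $E$ be the algebraic closure of the rational function field
$F(x_1,\dots,x_n,y_1,\dots,y_n)$, and let $z\in M(F^n)$. Call a row in $E^n$
{\it generic} if its entries are algebraically independent over $F$.

Suppose that two generic rows $h,h'$ differ only in the $i$-th entry. Let $k$ be
the algebraic closure in $E$ of the field generated over $F$ by the other
entries. Let $K$ be an algebraic closure of $k(t)$, where $t$ is a variable, and
let $X$ be the row obtained from $h$ by putting $t$ in the $i$-th place. There
are $k$-embeddings $K\arr E$ with $t\mapsto h_i$ and with $t\mapsto h_i'$. By
Corollary \ref{constant}, the symbol $\{z;\one,X\}$ has the same image under
both. Hence $\{z;h,h'\}=0$ in $\sss_n(E)$.

For $g\in\GL_n(F)$ we can pass from $gx$ to $y$ through generic rows, changing
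one entry at a time. So $\{z;gx,y\}=0$ for all $g$, and therefore
\[
\{z;x,gx\}=0\quad\text{for all } z\in M(F^n),\ g\in\GL_n(F).
\]
Taking $h=x$ in (\ref{delta}), we see that the composite
$\hh_n(F)\arr\hh_n(E)\arr\sss_n(E)$ is zero. Both maps are injective, so
$\hh_n(F)=0$. This completes the induction.
\end{proof}

\section{Homology of $\GL_n$ with finite coefficients}\label{finite-coeff}

We pass from Theorem \ref{h1} to stability by the method of \cite{gkrw}.

We work with chain complexes over $\Lambda$ that carry an extra grading by a
weight $n\ge0$. All tensor products are derived. Such a complex $X$ has
{\it level} $\ge c$ if $H_m(X(n))=0$ for all $n$ and all $m<2n+c$. Levels add
under tensor product over $\Lambda$.

An $E_\infty$-algebra $A$ in these complexes is {\it connected} if
$A(0)=\Lambda$. We then write $\overline{A}$ for its part of positive weight and
$BA=\Lambda\otimes_A\Lambda$ for its bar construction. This is again a connected
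$E_\infty$-algebra. Relative tensor products are pushouts of
$E_\infty$-algebras, so $B$ commutes with them.

\begin{lem}\label{bar}
Let $A$ be connected and let $c\ge0$. If $\overline{BA}$ has level $\ge c+1$,
then $\overline{A}$ has level $\ge c$.
\end{lem}
\begin{proof}
For $n\ge1$ the complex $BA(n)$ has a finite filtration with quotients
$(\overline{A}[1])^{\otimes r}(n)$, $r\ge1$, whose first step is $A(n)[1]$. The
quotients with $r\ge2$ involve only weights less than $n$. By induction on $n$
their homology lies in degrees at least $2n+r(c+1)\ge2n+c+2$. The long exact
sequence shows that $A(n)[1]$ has no homology below degree $2n+c+1$.
\end{proof}

Direct sum of vector spaces makes $R(n)=C_\ast(B\GL_n,\Lambda)$ into a connected
$E_\infty$-algebra $R$. The dimension gives a map from $R$ to the polynomial
algebra $N=\Lambda[\sigma]$, where $\sigma$ has weight $1$ and degree $0$. The
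homology of $\overline{BN}$ is a single class of weight $1$ and degree $1$.
Hence $B^2N(n)\simeq\Lambda[2n]$.

The next proposition is due to Galatius, Kupers and Randal-Williams
\cite[Section 6]{gkrw}. We recall the argument in order to identify the map.

\begin{prp}\label{e2}
Let $F$ be an infinite field and let $n\ge1$. Then
\[
H_m(B^2R(n))\simeq H_{m-2n}(\GL_n,\St(F^n)\otimes\St(F^n)),
\]
and $H_{2n}(B^2R(n))\arr H_{2n}(B^2N(n))$ is bijective.
\end{prp}
\begin{proof}
Consider the pointed bisimplicial set whose $(p,q)$-simplices, other than the
base point, are the decompositions $F^n=\bigoplus V_{ij}$ with $1\le i\le p$ and
$1\le j\le q$. The inner faces add adjacent rows or columns. The outer faces
delete an outer row or column if it is zero, and give the base point otherwise.
Then $B^2R(n)$ is the reduced chain complex of the pointed homotopy orbits of
$\GL_n$ on this bisimplicial set. In the same way $B^2N(n)$ is computed from the
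arrays of non-negative integers with sum $n$.

Let $T$ be the pointed simplicial set of filtrations
$0=U_0\se\dots\se U_p=F^n$. It is the double suspension of the Tits building. By
the Solomon--Tits theorem its reduced homology is $\St(F^n)$, in degree $n$. A
decomposition gives two filtrations, one by rows and one by columns, and hence
an element of $T_p\wedge T_q$. Any two filtrations have a common splitting, so
this map is bijective on $\GL_n$-orbits.

On stabilizers the map is the inclusion of $\prod\GL(V_{ij})$ in a block
triangular group. Nesterenko and Suslin proved that
$G\times\GL_b \arr U\rtimes(G\times\GL_b)$ is a homology isomorphism whenever
$G\se\GL_a$ and $U$ is a space of $a\times b$ matrices stable under both groups
\cite[\S1]{nesterenko-suslin}. Applying this one block at a time, we see that
our inclusion is a homology isomorphism. Thus $B^2R(n)$ is computed by the
homotopy orbits of $T\wedge T$. This gives the first assertion.

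The map to $B^2N(n)$ sends a pair of filtrations to the array of dimensions of a
common splitting. The normalized complexes of pairs of filtrations and of arrays
vanish above degree $2n$. In degree $2n$ their bases are the pairs of complete
flags and the permutation matrices. A pair of complete flags gives the identity
matrix exactly when the flags are equal. So the coefficient of the identity
matrix pulls back to the bilinear form of Theorem \ref{h0}. Therefore the map on
$H_{2n}$ is a nonzero map between spaces of dimension one.
\end{proof}

\begin{prp}\label{criterion}
Let $F$ be an infinite field with $\hh_n(F)=0$ for all $n$. Then
$H_m(\GL_n,\GL_{n-1};\Lambda)=0$ for $m<2n$.
\end{prp}
\begin{proof}
Let $C$ be the cone of $B^2R\arr B^2N$. By Proposition \ref{e2}, $B^2R$ has
level $\ge0$ and the map is bijective in weight $n$ and degree $2n$. By Lemma
\ref{words}, $H_{2n+1}(B^2R(n))=\hh_n(F)=0$. Hence $C$ has level $\ge3$.

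Put $Q=N\otimes_R\Lambda$. Then $B^2Q\simeq B^2N\otimes_{B^2R}\Lambda$, so
$\overline{B^2Q}\simeq C\otimes_{B^2R}\Lambda$. This complex is filtered with
quotients $C\otimes(\overline{B^2R}[1])^{\otimes r}$, $r\ge0$, so it has level
$\ge3$. Applying Lemma \ref{bar} twice, we find that $\overline{Q}$ has level
$\ge1$.

Let $S$ be the $R$-module defined as the cone of multiplication on $R$ by the
generator $\sigma$ of $H_0(R(1))$. Then $S(0)=\Lambda$, and
$H_m(S(n))=H_m(\GL_n,\GL_{n-1};\Lambda)$ for $n\ge1$. Moreover
$N\otimes_RS\simeq N/\sigma N=\Lambda$.

Filter $S$ by the submodules $\bigoplus_{j\ge a}S(j)$. On the quotients $S(a)$
the algebra $R$ acts through $\Lambda$. So for $n\ge1$ the acyclic complex
$(N\otimes_RS)(n)$ has a finite filtration with quotients
\[
Q(n-a)\otimes S(a),\qquad 0\le a\le n,
\]
whose first step is $S(n)$. By induction on $n$, the quotients with $a<n$ have
homology only in degrees at least $2(n-a)+1+2a=2n+1$. Hence $S(n)$ has homology
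only in degrees at least $2n$.
\end{proof}

If $F$ is algebraically closed and $l\ne\chr(F)$, we fix a primitive $l$-th root
of unity and write $\mathsf{c}_i\in H^{2i}(\GL_n,\z/l)$ for the \'etale Chern
classes of the standard representation.

\begin{thm}\label{main}
Let $F$ be algebraically closed and let $l$ and $n$ be positive integers. Then
\[
H_m(\GL_n(F),\GL_{n-1}(F);\z/l)=0 \quad \text{for } m<2n.
\]
If $l$ is a prime different from $\chr(F)$, this group is nonzero for $m=2n$.
\end{thm}
\begin{proof}
For $l$ prime the vanishing follows from Theorem \ref{h1} and Proposition
\ref{criterion}. The long exact coefficient sequences extend it to all $l$.

Let $l\neq\chr(F)$ be prime. The class $\mathsf{c}_n$ restricts to zero on
$\GL_{n-1}$. On the diagonal subgroup $\mu_l^n$ it is the product of the first
Chern classes of the $n$ coordinate characters, which is nonzero. So
$H_{2n}(\GL_{n-1},\z/l)\arr H_{2n}(\GL_n,\z/l)$ is not surjective.
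\end{proof}

\begin{cor}\label{sl}
Let $F$ be algebraically closed and let $l$ be a positive integer.
\par {\rm (i)} $H_m(\GL_n,\GL_{n-1};\z)$ is uniquely divisible for $m\le2n-2$
and divisible for $m=2n-1$.
\par {\rm (ii)} If $n\ge2$, then $H_m(\SL_n,\SL_{n-1};\z/l)=0$ for $m<2n$.
\end{cor}
\begin{proof}
Part (i) follows from the universal coefficient theorem. For (ii) we use the
spectral sequence
\[
H_p(F^\ast,H_q(\SL_n,\SL_{n-1};\z/l))\Rightarrow
H_{p+q}(\GL_n,\GL_{n-1};\z/l).
\]
Suppose that $H=H_q(\SL_n,\SL_{n-1};\z/l)$ is the first nonzero group and that
$q<2n$. Then $H=\mathfrak{a}H$ by Theorem \ref{main}, where $\mathfrak{a}$ is
the augmentation ideal of $\z[F^\ast]$. Every invertible matrix over $F$ is a
scalar multiple of one of determinant $1$. So $F^\ast$ acts trivially on the
homology of $\SL_n$ and of $\SL_{n-1}$, and $\mathfrak{a}^2H=0$. Thus $H=0$, a
contradiction.
\end{proof}

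\section{The Friedlander--Milnor conjecture in lower degrees}\label{lower}

In this section $F$ is algebraically closed. For a prime $l\ne\chr(F)$ the
\'etale cohomology rings of $B\GL_n$ and $B\SL_n$ are
$\z/l[\mathsf{c}_1,\dots,\mathsf{c}_n]$ and
$\z/l[\mathsf{c}_2,\dots,\mathsf{c}_n]$. Friedlander's form of the conjecture
states that they map isomorphically to the cohomology of the discrete groups
\cite{friedlander-mislin}. The stable case is known.

\begin{thm}[\cite{quillen}, \cite{suslin1983}, \cite{suslin1984}]\label{stable}
If $l\ne\chr(F)$, then
$H^\ast(\GL(F),\z/l)=\z/l[\mathsf{c}_1,\mathsf{c}_2,\dots]$.
\end{thm}

If $l=\chr(F)$, the groups $K_i(F)$ are uniquely $l$-divisible for $i>0$
\cite{hiller}, and so $H_m(\GL(F),\z/l)=0$ for $m>0$. The splitting
$B\GL(F)^+\simeq B\SL(F)^+\times BF^\ast$ gives both statements for $\SL(F)$,
with $\mathsf{c}_1$ omitted.

\begin{cor}\label{friedlander}
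Let $G=\GL_n$ or $\SL_n$ and let $0<m\le2n$.
\par {\rm (i)} If $l\ne\chr(F)$, then
$H^m_{\text{\rm \'et}}(BG_F,\z/l)\arr H^m(G(F),\z/l)$ is bijective.
\par {\rm (ii)} If $l=\chr(F)$, then $H_m(G(F),\z/l)=0$.
\end{cor}
\begin{proof}
By Theorem \ref{main} and Corollary \ref{sl}(ii), $H_m(G(F),\z/l)$ maps
isomorphically to the homology of the stable group for $m\le2n$. The classes
$\mathsf{c}_i$ with $i>n$ have degree greater than $2n$. So both claims follow
from the stable case.
\end{proof}

\begin{cor}\label{FMC}
Let $G=\GL_n(\C)$ or $\SL_n(\C)$ and let $A$ be a finite abelian group. Then
$H_m(BG,A) \arr H_m(BG^{\rm top},A)$ is bijective for $m \le 2n$.
\end{cor}
\begin{proof}
Over $\C$ the \'etale Chern classes are the pullbacks of the topological ones.
So for $A=\z/l$ with $l$ prime this is Corollary \ref{friedlander}(i). As
$BG^{\rm top}$ has no homology in odd degrees, the relative homology of
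$BG\arr BG^{\rm top}$ with coefficients in $\z/l$ vanishes up to degree $2n+1$.
This vanishing passes to any finite $A$.
\end{proof}

\begin{exa}
We get $H_4(\SL_2(\C),\z/l)\simeq\z/l$ for every prime $l$. This group surjects
onto the $l$-torsion of $H_3(\SL_2(\C),\z)$, with kernel
$H_4(\SL_2(\C),\z)\otimes\z/l$. By the Bloch--Wigner exact sequence,
$H_3(\SL_2(\C),\z)$ contains $\q/\z$ \cite[App. A]{dupont-sah}. Hence the kernel
is zero, and $H_4(\SL_2(\C),\z)$ is divisible.
\end{exa}

\begin{rem}
The first case of the conjecture for $\SL_2(\C)$ that is not covered is the
vanishing of $H_5(\SL_2(\C),\z/l)$. Going further in this way would require the
groups $H_j(\GL_n,M(F^n))$ for $j\ge2$, and the argument of Section
\ref{symbols} does not determine them.
\end{rem}

\section{Some generalizations}\label{generalization}

For an infinite field with $F^\ast=(F^\ast)^l$, the group
$H_m(\GL_n,\GL_{n-1};\z/l)$ is shown in \cite{gkrw} to vanish for $m<3n/2$. Our
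proof needs only a few more roots than this hypothesis provides. Call an
infinite field {\it $l$-admissible} if each of its elements is an $l$-th power
and each nonconstant polynomial of degree less than $l$ over it has a root in
it.

\begin{thm}\label{general}
Let $l$ be a prime and let $F$ be $l$-admissible. Then
$H_m(\GL_n,\GL_{n-1};\z/l)=0$ for $m<2n$.
\end{thm}
\begin{proof}
By Proposition \ref{criterion} it suffices to prove Theorem \ref{h1} for
$l$-admissible fields. Over such a field all polynomials of degree less than $l$
split, and so do all binomials $T^l-a$. For any infinite field $K$, let
$\widehat{K}$ be the algebraic extension obtained by repeatedly adjoining the
roots of polynomials of these two kinds. It is $l$-admissible, and every
embedding of $K$ in an $l$-admissible field extends to $\widehat{K}$.

Repeat Section \ref{symbols} with $l$-admissible fields in place of
algebraically closed ones, and with $\widehat{K}$ in place of the algebraic
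closure of $K$. Three points need comment.

First, a basis of $D$ is now given by all monic irreducible polynomials. Define
$J_t$ to be zero on the basis tensors that involve a nonlinear polynomial. It
still kills decomposable tensors.

Second, the proof of Proposition \ref{euclid} uses roots only in the choice of
the $p_i$ in Step 2. So the proposition holds for $d<l$. It also holds for
$z=c_n$ when the $X_i$ are monic of degree $l$ and each has a root in $k$. This
covers the polynomials $s^l+p_1-p_i$, so $J_t=0$. Hence Corollary \ref{constant}
holds for rows of degree one, which is the only case used afterwards.

Third, Lemma \ref{special} is needed only for $E=\widehat{F(x,y)}$. A finitely
generated $F$-subalgebra of $E$ lies in the top of a tower
\[
F[x,y,1/f]=B_0\se B_1\se\dots\se B_r,\qquad B_{i+1}=B_i[T]/(g_i),
\]
for a suitable nonzero polynomial $f$, where each $g_i$ is monic and either has
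degree less than $l$ or has the form $T^l-a$. Since $F$ is infinite, there is an
$F$-homomorphism $B_0\arr F$. Since $F$ is $l$-admissible, it extends step by
step to $B_r$. This replaces the Nullstellensatz.
\end{proof}

\begin{cor}
For an infinite field $F$ the following conditions are equivalent.
\par {\rm (i)} Every element of $F$ is a square.
\par {\rm (ii)} $H_m(\GL_n,\GL_{n-1};\z/2)=0$ for all $n \geq 1$ and all $m<2n$.
\end{cor}
\begin{proof}
Condition (i) says that $F$ is $2$-admissible, so it implies (ii) by Theorem
\ref{general}. The case $m=n=1$ of (ii) is $F^\ast\otimes\z/2=0$, which is (i).
\end{proof}

\begin{thebibliography}{99}

\bibitem{amrani} Amrani, I. The Friedlander-Milnor conjectures. Preprint,
arXiv:1511.06101.

\bibitem{crr} Charlton, S., Radchenko, D., Rudenko, D. Multiple polylogarithms
and the Steinberg module. Preprint, arXiv:2505.02202.

\bibitem{dupont-sah} Dupont, J. L., Sah, C. H. Scissors congruences. II.
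J. Pure Appl. Algebra {\bf 25} (1982), 159--195.

\bibitem{friedlander-mislin} Friedlander, E. M., Mislin, G. Cohomology of
classifying spaces of complex Lie groups and related discrete groups.
Comment. Math. Helv. {\bf 59} (1984), 347--361.

\bibitem{gkrw} Galatius, S., Kupers, A., Randal-Williams, O. $E_\infty$-cells
and general linear groups of infinite fields. Duke Math. J. (2025);
arXiv:2005.05620.

\bibitem{goncharov} Goncharov, A. B. Multiple polylogarithms and mixed Tate
motives. Preprint, arXiv:math/0103059.

\bibitem{hiller} Hiller, H. L. $\lambda$-rings and algebraic $K$-theory.
J. Pure Appl. Algebra {\bf 20} (1981), 241--266.

\bibitem{krs} Kupers, A., Rudenko, D., Sierra, I. The Goncharov Lie coalgebra of
a field. Preprint, arXiv:2606.23863.

\bibitem{mnp} Miller, J., Nagpal, R., Patzt, P. Stability in the
high-dimensional cohomology of congruence subgroups. Compos. Math. {\bf 156}
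(2020), 822--861.

\bibitem{mpw} Miller, J., Patzt, P., Wilson, J. C. H. On rank filtrations of
algebraic $K$-theory and Steinberg modules. arXiv:2303.00245.

\bibitem{milnor} Milnor, J. On the homology of Lie groups made discrete.
Comment. Math. Helv. {\bf 58} (1983), 72--85.

\bibitem{mirzaii} Mirzaii, B. Homology of $\GL_n$ over algebraically closed
fields. J. Lond. Math. Soc. (2) {\bf 76} (2007), 605--621; arXiv:math/0703337.

\bibitem{morel} Morel, F. On the Friedlander-Milnor conjecture for groups of
small rank. Current Developments in Mathematics 2010, 45--93, International
Press, 2011.

\bibitem{nesterenko-suslin} Nesterenko, Yu. P., Suslin, A. A. Homology of the
general linear group over a local ring, and Milnor's $K$-theory. Izv. Akad. Nauk
SSSR Ser. Mat. {\bf 53} (1989), 121--146.

\bibitem{quillen} Quillen, D. On the cohomology and $K$-theory of the general
linear groups over a finite field. Ann. of Math. (2) {\bf 96} (1972), 552--586.

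\bibitem{suslin1983} Suslin, A. A. On the $K$-theory of algebraically closed
fields. Invent. Math. {\bf 73} (1983), 241--245.

\bibitem{suslin1984} Suslin, A. A. On the $K$-theory of local fields.
J. Pure Appl. Algebra {\bf 34} (1984), 301--318.

\bibitem{suslin1985} Suslin, A. A. Homology of $\GL_n$, characteristic classes
and Milnor $K$-theory. Proc. Steklov Inst. Math. {\bf 3} (1985), 207--225.

\end{thebibliography}

\end{document}
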